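\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Cc}{\mathscr C}
\newcommand{\Kc}{\mathscr K}
\newcommand{\Vc}{\mathscr V}
\newcommand{\Lc}{\mathscr L}
\newcommand{\Rc}{\mathscr R}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\dd}{{\rm d}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\one}{{\bf 1}}

\title{Green currents, hyperbolicity and periodic points of arbitrary invertible horizontal-like maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
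We study invertible horizontal-like maps of main degree $d\geq2$ in $\C^k$, with no assumption on the other dynamical degrees. The normalized pull-backs of all vertical positive closed currents converge to the Green current, uniformly and faster than any power of $1/n$. The equilibrium measure is hyperbolic. It is the only measure of maximal entropy, and saddle periodic points are equidistributed with respect to it.
\end{abstract}

\section{Introduction}

This paper deals with invertible horizontal-like maps in arbitrary dimension. Its aim is to remove the hypothesis on the dynamical degrees under which their finer properties have been obtained so far.

Such a map $f$ sends a vertical open subset of a convex domain $D=M\times N\subset\C^p\times\C^{k-p}$ biholomorphically onto a horizontal one. Dinh and Sibony \cite{DS} associated to it a main dynamical degree $d$, Green currents $T_\pm$ and a mixing measure $\mu=T_+\wedge T_-$ of maximal entropy $\log d$. Their convergence theorem, which also covers random iteration, says that $d^{-n}(f^n)^*R_n\to T_+$ if the $R_n$ are uniformly bounded normalized vertical positive closed forms. For general currents $R_n$, they obtain an inequality between the limit values and $T_+$.

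The later theory rests on the assumption
\begin{equation}\label{MA}
d>\max(d^+_{p-1},d^-_{k-p-1}).
\end{equation}
Here $d_s^+$ (resp. $d_s^-$) is the maximal growth rate of the mass of horizontal (resp. vertical) positive closed currents of bidimension $(s,s)$ under $f_*$ (resp. $f^*$). By Bianchi, Dinh and Rakhimov \cite{BDR1}, (\ref{MA}) means that $d$ exceeds all the other degrees. Under this condition, Dinh, Nguy\^en and Sibony \cite{DNS} proved that $T_\pm$ are the only invariant currents and that $\mu$ is hyperbolic and exponentially mixing. The Green currents are then woven, with H\"older super-potentials \cite{BDR2}, and Luo and Zhou \cite{LZ1} showed that saddle points are equidistributed. In dimension 2, (\ref{MA}) just says that $d\geq2$; for this case see Dujardin \cite{Du}, and \cite{BLS1,BLS2} for H\'enon maps.

For $k\geq3$ the condition can fail. If $h$ is H\'enon-like of degree $d$ in $\C^2$, then $(t,x)\mapsto(2t,h(x))$ is horizontal-like with $p=2$ and $d_1^+=d$. Its equilibrium measure lies on a hypersurface. So the regularity of super-potentials, on which these works rely, is false in general.

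We prove that for {\it every} invertible horizontal-like map with $d\geq2$:
\begin{enumerate}
\item $d^{-n}(f^n)^*R\to T_+$ uniformly over all normalized vertical positive closed currents $R$, with speed $O(n^{-s})$ for every $s$ (Theorem \ref{speed}). The uniform convergence also holds for random iteration (Theorem \ref{random}).
\item $\mu$ has $p$ positive and $k-p$ negative Lyapounov exponents and is the unique measure of maximal entropy (Theorem \ref{entropy}).
\item Saddle periodic points are equidistributed with respect to $\mu$, and their multipliers reflect its exponents (Theorem \ref{periodic}).
\end{enumerate}
We know of no earlier proof of the uniqueness in 2 for general maps in dimension $k\geq3$, even under (\ref{MA}). For regular polynomial automorphisms it is due to De Th\'elin \cite{dT2}. On compact K\"ahler manifolds with a dominant degree, Luo and Zhou \cite{LZ2} have recently treated such questions by symbolic dynamics. One conclusion of \cite{DNS} is not recovered here: without (\ref{MA}), we do not prove that $\mu$ is exponentially mixing.

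In Section \ref{currents}, we use the structural discs of \cite{DS} to show that the masses of $\ddc$ of the iterated test forms are summable. This is our substitute for (\ref{MA}). A regularization at exponentially small scale, as in \cite{DNS,DS2}, costs a factor $n$, and summability is just enough to absorb it (Section \ref{iteration}).

De Th\'elin's method \cite{dT1} for hyperbolicity loses factors $e^{\epsilon n}$ and therefore needs a gap between the degrees. We show instead, in Section \ref{translations}, that small translations inserted between the iterates reduce the growth of $(p-1)$-dimensional currents to $d^nn^{-k-1}$. In Section \ref{exponents}, the theory of Ledrappier and Young \cite{LY}, used for H\'enon maps in \cite{BLS1}, provides a constant times $d^n$ unstable discs which survive these translations. So their dimension is at least $p$. The last two sections use the product map $(f,f^{-1})$ introduced in \cite{DS}.

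\section{Currents and horizontal-like maps}\label{currents}

\noindent{\bf $\bullet$ Notation.} Let $M\subset\C^p$ and $N\subset\C^{k-p}$ be bounded convex domains, $1\leq p<k$, and $D:=M\times N$. We write $x=(z,w)$, $\ddc=\frac i\pi\partial\overline\partial$ and $\omega=\ddc|x|^2$. Let $\B_r$ be the ball of center $0$ and radius $r$, and $\tau_\eta$ the translation by $\eta$. The constants $c,C>0$ may change from line to line.

A subset of $D$ is {\it vertical} (resp. {\it horizontal}) if its projection is relatively compact in $M$ (resp. $N$). Let $\Cc_v^1(D)$ be the set of vertical positive closed $(p,p)$-currents which are {\it normalized}, i.e. whose slices by $\{w=const\}$ have mass 1. The set $\Cc^1_h(D)$ of normalized horizontal positive closed $(k-p,k-p)$-currents is defined similarly. For the smooth forms constructed below, positivity is meant in the strong sense.

An {\it invertible horizontal-like map} is an injective holomorphic map $f$ whose graph is a closed $k$-dimensional submanifold of $D\times D$ contained in $(M'\times N)\times(M\times N')$, for some convex domains $M'\Subset M$ and $N'\Subset N$. Let $M_t,N_t$ be the $t$-neighbourhoods of $M',N'$, and $D_t:=M_t\times N_t$. After a dilation, we can assume $D_9\Subset D$. Put $\Kc:=\bigcap_{n\in\mathbb Z}f^n(D)$, $\Lc_v:=d^{-1}f^*$ and $\Lc_h:=d^{-1}f_*$. We use the following results of \cite{DS}.
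\begin{itemize}
\item[(A)] If $R\in\Cc_v^1(D)$ and $T\in\Cc^1_h(D)$, then $R\wedge T$ is a probability measure. In particular, normalized currents supported in a fixed vertical set have locally bounded mass. The operators $\Lc_v,\Lc_h$ preserve $\Cc^1_v(D),\Cc^1_h(D)$ respectively (Theorem 3.1, Propositions 3.3, 4.2).
\item[(B)] If $R,T$ are smooth, then $\Lc_v^mR\wedge\Lc_h^nT\to\mu=T_+\wedge T_-$ as $m,n\to\infty$. The measure $\mu$ is mixing, and $h_\mu(f)=h_{top}(f|_\Kc)=\log d$ (Theorems 7.1, 7.10, 8.1, Proposition 7.8).
\item[(C)] Let $R_n\to R$ and $T_n\to T$, with supports in a fixed vertical, resp. horizontal, set. Let $\varphi$ be continuous and p.s.h. near a compact set containing all the sets ${\rm supp}R_n\cap{\rm supp}T_n$ and ${\rm supp}R\cap{\rm supp}T$. Then $\limsup\langle R_n\wedge T_n,\varphi\rangle\leq\langle R\wedge T,\varphi\rangle$ (Proposition 3.5).
\end{itemize}

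Fix a smooth radial p.s.h. function $U_1$ on $\C^k$, constant on $\B_{1/2}$ and equal to $\log|\eta|$ outside $\B_1$. For $0<r\leq1$ put
$$U_r(\eta):=U_1(\eta/r)+\log r,\qquad\Omega_r:=(\ddc U_r)^k.$$
Then $\log r\leq U_r-U_1\leq0$, and $\Omega_r$ is a smooth radial probability measure on $\overline\B_r$.

Let $R_*\in\Cc_v^1(D)$ be the average of the planes $\{z=a+Bw\}$ for a smooth density in $(a,B)$. We choose the density positive near $\overline M_4\times\{0\}$ and carried by planes with $a+B\overline N\subset M_{9/2}$. Then $R_*$ is smooth and strictly positive on $\overline M_4\times\overline N$. Construct in the same way $T_*\in\Cc^1_h(D)$, supported in $M\times N_4$ and strictly positive on $\overline M\times\overline N_3$. Put $\Phi_*:=|x|^2T_*$ and $S_*:=\ddc\Phi_*=\omega\wedge T_*$.

\medskip\noindent{\bf $\bullet$ Test forms.} Let $\Vc$ be the set of normalized positive closed $(p,p)$-currents on $M\times N_5$ supported in $\overline M_5\times N_5$. Let $\Vc'\subset\Vc$ consist of the currents of $\Cc_v^1(D)$ supported in $\overline{M'}\times N$. The operator $\Lc_v$ sends both $\Vc$ and $\Cc^1_v(D)$ into $\Vc'$.

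A {\it test form} is a smooth real $(k-p,k-p)$-form $\Phi$ on $M_6\times N$, supported in $M_6\times\overline N_4$, with $\ddc\Phi\geq0$. Let $m(\Phi)$ and $\osc(\Phi)$ be the supremum and the oscillation of $R\mapsto\langle R,\Phi\rangle$ on $\Vc$. Let $m'(\Phi)$ and $\osc'(\Phi)$ be the same quantities on $\Vc'$, and
$$\gap(\Phi):=m(\Phi)-m'(\Phi)\leq\osc(\Phi)-\osc'(\Phi).$$
The form $\Lc_h\Phi$ is a test form, defined on $D$ and supported in $M\times\overline{N'}$. It satisfies $m(\Lc_h\Phi)\leq m'(\Phi)$ and $\osc(\Lc_h\Phi)\leq\osc'(\Phi)$. This remains true when $\Phi$ is only defined on $M_1\times N$. For a positive horizontal form $S$, we denote by $\|S\|$ its mass on $M_3\times N$.

\begin{lemma}\label{basic}
There is $c>0$, depending only on the domains, such that for every test form $\Phi$:
\begin{itemize}
\item[(a)] $m(\Phi)-\langle R,\Phi\rangle\leq c\|R\|_\infty\gap(\Phi)$ for every continuous $R\in\Vc$ supported in $\overline M_4\times N_5$;
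\item[(b)] $\|\ddc\Phi\|\leq c\,\gap(\Phi)$;
\item[(c)] $\osc'(\Phi)\leq c\,\gap(\Phi)\log(1/r)+cr\|\Phi\|_{\Cc^1}$ for $0<r\leq1/2$.
\end{itemize}
\end{lemma}
\begin{proof}
We tilt the structural discs of \cite[Section 2]{DS}. For $\theta$ in a thin connected neighbourhood $V$ of $[0,1]$ in $\C$, define
$$h_\theta(z,w):=\big(\theta z+(1-\theta)(a+Bw'),w'\big),\qquad w':=w+(\theta-1)b.$$
Given $R^1\in\Vc'$, let $R^\theta$ be the average of $(h_\theta)_*R^1$, where $(a,B)$ has the density defining $R_*$ and $b$ has a smooth density on the unit ball. By convexity, $R^\theta\in\Vc$, and $R^0=R_*$. The function $\phi(\theta):=\langle R^\theta,\Phi\rangle$ is subharmonic \cite[Theorem 2.1]{DS}.

For $\theta$ near $0$, averaging in $(a,b)$ is a convolution with a smooth kernel depending smoothly on $\theta$. Hence $\|R^\theta-R_*\|_\infty\leq C|\theta|$, uniformly in $R^1$. So there are $r_0,c_0>0$ such that $R^\theta\geq c_0\omega^p$ on $\overline M_4\times N_5$ for $|\theta|\leq r_0$.

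The function $m(\Phi)-\phi$ is non-negative and superharmonic on $V$. Its mean on $\{|\theta|\leq r_0\}$ is therefore at most a constant times its value at 1. Choose $\theta$ in this disc with
\begin{equation}\label{harnack}
m(\Phi)-\langle R^\theta,\Phi\rangle\leq C\big(m(\Phi)-\langle R^1,\Phi\rangle\big).
\end{equation}
If $R$ is as in (a), we can write $R^\theta=tR+(1-t)R'$ with $R'\in\Vc$ and $t=c_1/\|R\|_\infty$. Then $t(m(\Phi)-\langle R,\Phi\rangle)$ is bounded by the left hand side of (\ref{harnack}). Optimizing in $R^1$ gives (a).

Let $\chi(z)\geq0$ be smooth, supported in $M_4$ and equal to 1 on $M_3$. For a fixed small $t>0$, we have $R^\theta+t\,\ddc(\chi\omega^{p-1})\in\Vc$. Thus $t\|\ddc\Phi\|\leq m(\Phi)-\langle R^\theta,\Phi\rangle$, which gives (b).

Finally let $R\in\Vc'$. The function $v(\eta):=\langle(\tau_\eta)_*R,\Phi\rangle-m(\Phi)$ is p.s.h. and non-positive on $\B_3$. Applying (a) to $R*\Omega_1$, we get $\sup_{\B_1}v\geq-C\gap(\Phi)$. Since $\sup_{\B_r}v$ is convex in $\log r$, we deduce $\sup_{\B_r}v\geq-C\gap(\Phi)\log(1/r)$. Moreover, $|v(\eta)-v(0)|\leq C|\eta|\|\Phi\|_{\Cc^1}$. This proves (c).
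\end{proof}

If $\Phi_n:=\Lc_h^n\Phi$, then
\begin{equation}\label{tele}
\gap(\Phi_n)\leq m(\Phi_n)-m(\Phi_{n+1}),\qquad\gap(\Phi_n)\leq\osc(\Phi_n)-\osc(\Phi_{n+1}).
\end{equation}
Together with (b), this gives
\begin{equation}\label{summable}
\sum_{n\geq0}\|\ddc\Phi_n\|\leq c\,\osc(\Phi).
\end{equation}

\section{Random iteration}\label{iteration}

Let $(f_n)$ be invertible horizontal-like maps on $D$ with the same $M',N'$, and let $\Lc_{v,n},\Lc_{h,n}$ be the associated operators. The Green current $T_+$ of the sequence is the limit of $\Lc_{v,1}\cdots\Lc_{v,n}R_*$ \cite[Theorem 5.1]{DS}.

\begin{theorem}\label{random}
Assume that the first and second derivatives of $f_n^{-1}$ on $D_6\cap f_n(D_6)$ are bounded uniformly in $n$. Then there is $\gamma>0$ such that, for every smooth horizontal $(k-p,k-p)$-form $\Phi$,
$$\sup_{R\in\Cc^1_v(D)}|\langle\Lc_{v,1}\cdots\Lc_{v,n}R-T_+,\Phi\rangle|=O(n^{-\gamma}).$$
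\end{theorem}
\begin{proof}
Applying $\Lc_{h,1}$ and shifting the indices, we can assume that $\Phi$ is real and supported in $M\times\overline{N'}$. It is then the difference of the test forms $\Phi+A\Phi_*$ and $A\Phi_*$, for $A$ large. So we can assume that $\Phi$ is a test form.

Put $\Phi_n:=\Lc_{h,n}\cdots\Lc_{h,1}\Phi$ and $o_n:=\osc(\Phi_n)$. The inequalities (\ref{tele}) still hold. By the chain rule, $\|\Phi_n\|_{\Cc^1}\leq C_\Phi e^{An}$ with $A$ independent of $\Phi$. Lemma \ref{basic}(c) with $r=e^{-(A+1)n}$ gives
$$o_{n+1}\leq\osc'(\Phi_n)\leq Cn(o_n-o_{n+1})+cC_\Phi e^{-n}.$$
Hence $o_{n+1}\leq\big(1-\frac1{1+Cn}\big)o_n+cC_\Phi e^{-n}$, and $o_n=O(n^{-\gamma})$ with $\gamma=1/C$. For $j>n$ and $R\in\Cc^1_v(D)$, the number $\langle\Lc_{v,1}\cdots\Lc_{v,j}R,\Phi\rangle$ is a value of $\langle\cdot,\Phi_n\rangle$ on $\Vc$. These values fill an interval of length $o_n$, and the theorem follows.
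\end{proof}

The hypothesis is automatic for a constant sequence. This gives the following result.

\begin{corollary}\label{rigid}
For every invertible horizontal-like map, $\Lc_v^nR\to T_+$ uniformly on $\Cc_v^1(D)$ and $\Lc_h^nT\to T_-$ uniformly on $\Cc_h^1(D)$. In particular, $T_\pm$ are the only invariant currents in these sets.
\end{corollary}

\begin{remark}\rm
Some bound on $(f_n)$ is necessary. Take $f_n(z,w)=(z^2+a_nw,a_nz)$ on $\{|z|<2,|w|<2\}$, with $a_n=4^{-2^n}$. Along an orbit, $\big||z_{j-1}|^2-|z_j|\big|\leq2a_j$. If $z_n=0$, we get $|z_j|\leq2\cdot4^{-2^j}$ for $j\leq n$, so $|z_0|\leq1/2$. If $|z_n|\geq3/4$, we get $|z_0|\geq3/4$. Thus $T_+$ is supported in $\{|z|\geq3/4\}$, and the pull-backs of $[z=0]$ do not converge to it.
\end{remark}

\section{Small translations}\label{translations}

From now on, $f$ is a fixed invertible horizontal-like map with $d\geq2$. There is $C_f$ such that $\|\Lc_hS\|\leq C_f\|S\|$ for all positive forms $S$ supported in $M\times\overline N_4$.

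\begin{proposition}\label{noise}
There is $\epsilon_0>0$ with the following property. Let $0<\epsilon\leq\epsilon_0$, let $n_*$ be large enough and let $n>n_*$. Let $S$ be a smooth positive closed form of bidimension $(p-1,p-1)$ on $D$, supported in $M\times\overline N_4$. Then there are vectors $\eta_j$, with $|\eta_j|\leq e^{-5\epsilon(n-j)}$ and $\eta_j=0$ for $n-j<n_*$, such that
$$g:=f\circ\tau_{\eta_{n-1}}\circ f\circ\cdots\circ\tau_{\eta_1}\circ f$$
satisfies $\|g_*S\|\leq Cn^{-k-1}d^n\|S\|$. The constant $C$ is independent of $n$ and $S$.
\end{proposition}

We first prove a lemma. Put $\pi(x,\eta):=x$ and $H(x,\eta):=x-\eta$. For a form $\beta(\eta)$ with compact support in $\B_{3/2}$, define $S*\beta:=\pi_*(H^*S\wedge\beta)$ on $M_1\times N$. This operation preserves positivity and, for $S$ closed, commutes with $\ddc$ acting on $\beta$. For a fixed smooth $\beta$, we have $\|S*\beta\|_\infty\leq C\|S\|$.

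\begin{lemma}\label{potential}
Let $S$ be as above, but supported in $M\times\overline{N'}$, and let $0<r\leq1/2$. There is a test form $\Psi$ on $M_1\times N$ such that $\ddc\Psi\geq S*\Omega_r$ and $|\langle R,\Psi\rangle|\leq c\|S\|\log(1/r)$ for $R\in\Vc'$. Consequently,
$$\sum_{j\geq1}\|\Lc_h^j(S*\Omega_r)\|\leq c\|S\|\log(1/r).$$
The constant $c$ depends only on the domains.
\end{lemma}
\begin{proof}
We can assume $\|S\|=1$. Put $\Theta_r:=(\ddc U_r)^{k-1}$. Let $\chi\geq0$ be a cut-off function on $\B_{3/2}$, equal to 1 near $\overline\B_1$. The form $\widetilde\Theta_r:=\ddc\big(\chi U_r(\ddc U_r)^{k-2}\big)$ differs from $\chi\Theta_r$ by a smooth form independent of $r$. So, for a constant $C$ large enough,
\begin{equation}\label{T}
T:=S*\widetilde\Theta_r+CT_*\geq S*(\chi\Theta_r)\geq0.
\end{equation}
The form $T$ is closed and horizontal. Its slice mass is $C$, because $S*\widetilde\Theta_r$ is $\ddc$ of a horizontal form.

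The measure $\Omega':=\ddc U_1\wedge\Theta_r$ is smooth, supported in $\overline\B_1$ and independent of $r$. Hence $S*\Omega'\leq C'S_*$. Define
$$\Psi:=S*\big((U_r-U_1)\Theta_r\big)+C'\Phi_*.$$
Then $\ddc\Psi=S*\Omega_r-S*\Omega'+C'S_*\geq S*\Omega_r$. The first term of $\Psi$ lies between $(\log r)T$ and $0$, so (A) gives the bound on $\langle R,\Psi\rangle$. The last assertion is (\ref{summable}) applied to $\Lc_h\Psi$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{noise}.} Take $\epsilon_0:=2^{-k-1}/(15c)$, with $c$ as in Lemma \ref{potential}. Start at time $t=1$ with $S_1:=\Lc_hS$. Suppose that $S_t$ is constructed and $n-t\geq n_*$, and apply the lemma with $r=e^{-5\epsilon(n-t)}$. There are at least $(n-t)/3$ integers $j$ in $[1,(n-t)/2]$. For one of them,
$$\|\Lc_h^j(S_t*\Omega_r)\|\leq15c\epsilon\|S_t\|\leq2^{-k-1}\|S_t\|.$$
The left hand side is an average over translations. So there is $\eta_t\in\overline\B_r$ such that $S_{t+j}:=\Lc_h^j(\tau_{\eta_t})_*S_t$ has mass at most $2^{-k-1}\|S_t\|$. We set the intermediate $\eta$'s equal to 0 and continue from time $t+j$.

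Each step leaves at least half of the remaining time. So at least $\log_2((n-1)/n_*)$ steps are performed before $n-t<n_*$. The remaining iterations cost at most $C_f^{n_*}$. \hfill$\square$

\section{Lyapounov exponents and entropy}\label{exponents}

The main result of this section is the following.

\begin{theorem}\label{entropy}
The measure $\mu$ has $p$ strictly positive and $k-p$ strictly negative Lyapounov exponents. It is the only invariant probability measure of entropy $\log d$.
\end{theorem}

Let $\nu$ be an ergodic measure of entropy $\log d$; it is carried by $\Kc$. Let $u$ be the number of its positive exponents, counted with complex multiplicity. By Ruelle's inequality, $u\geq1$. By ergodic decomposition, it suffices to show that $\nu$ is hyperbolic with $u=p$ and that $\nu=\mu$.

\medskip\noindent{\bf $\bullet$ Pesin theory.} We use results of \cite{LY}, stated there for $\Cc^2$ diffeomorphisms of compact manifolds. They apply here for the following reason. Extend $f$ and $f^{-1}$ from a neighbourhood of $\Kc$ to smooth self-maps $f_1,f_2$ of a large torus. Let $\iota$ be a diffeomorphism of the torus which is a strong linear contraction near 0. Then $(x,y)\mapsto(x',\iota(x-f_2(x')))$, with $x':=y+f_1(x)$, is a diffeomorphism. It sends $(x,0)$ to $(f(x),0)$ for $x$ near $\Kc$, and the additional exponents are negative.

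Let $\lambda>0$ be smaller than the modulus of every non-zero exponent of $\nu$, and fix $\epsilon<\min(\epsilon_0,\lambda/10,1/10)$. Almost everywhere, we have a splitting $\C^k=E^u_x\oplus E^{cs}_x$ and a Lyapounov norm $|\cdot|_x$, which is the maximum of Hermitian norms on the two factors. They satisfy
$$|v|\leq|v|_x\leq\ell(x)|v|,\qquad\ell(f^{\pm1}(x))\leq e^\epsilon\ell(x),$$
for a measurable function $\ell$. In these norms, $Df$ expands $E^u$ by at least $e^\lambda$ and has norm at most $e^\epsilon$ on $E^{cs}$. The last bound is $e^{-\lambda}$ if $\nu$ is hyperbolic. Fix a small $\delta>0$ such that the non-linear part of $f$ is $\epsilon/10$-Lipschitz on the box $\{x+v:|v|_x<\delta/\ell(x)\}$.

For $s\leq\delta/\ell(x)$, a {\it disc of radius $s$ at $x$} is a graph
$$\{x+v+\gamma(v):v\in E_x^u,\ |v|_x<s\},$$
where $\gamma$ is holomorphic with values in $E^{cs}_x$, is $1/2$-Lipschitz, and satisfies $|\gamma(0)|_x\leq s/2$. It lies in the box of radius $s$. The usual graph transform gives:
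\begin{itemize}
\item[(G)] Let $V$ be a disc of radius $s$ at $x$, let $|\eta|_{f(x)}\leq\epsilon s/10$, and let $s'=e^{3\epsilon}s\leq\delta/\ell(f(x))$. Then $f(V)+\eta$ contains a disc of radius $s'$ at $f(x)$. If $\nu$ is hyperbolic, we can take any $s'\leq\delta/\ell(f(x))$ in $[e^{-3\epsilon}s,e^{3\epsilon}s]$.
\end{itemize}
Indeed, the base is expanded by almost $e^\lambda$ and the slope stays below $1/2$. The new value of $|\gamma(0)|$ is at most $(e^\epsilon+\epsilon)s/2$, or $(e^{-\lambda}+\epsilon)s/2$ in the hyperbolic case.

The local unstable manifold $W_s(x)$ is a disc of radius $s$ with $\gamma(0)=0$. If $y\in W_{\delta/\ell(x)}(x)$ and $f(y)$ lies in the box of radius $\delta/\ell(f(x))$ at $f(x)$, then $f(y)\in W_{\delta/\ell(f(x))}(f(x))$.

By \cite[Section 3.1 and Corollary 5.3]{LY}, there is a measurable partition $\xi$ such that $f^{-1}\xi$ refines $\xi$, almost every atom $\xi(x)$ is a bounded neighbourhood of $x$ in its unstable manifold, and
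$$H_\nu(f^{-1}\xi\,|\,\xi)=h_\nu(f)=\log d.$$
This holds also in the presence of zero exponents. We can replace $\xi$ by $f^{-j}\xi$, whose atoms shrink as $j\to\infty$. So there are a set $G$ with $\nu(G)>0$ and constants $\ell_0$, $s_0:=\delta/\ell_0$ and $s_1>0$ such that
\begin{equation}\label{G}
\ell(x)\leq\ell_0,\qquad W_{s_1}(x)\subset\xi(x)\subset W_{s_0/4}(x)\qquad\mbox{for }x\in G.
\end{equation}
By Egorov's theorem, we can also assume that the Birkhoff averages of each continuous function converge uniformly on $G$.

\medskip\noindent{\bf $\bullet$ Counting unstable discs.} It is essential that no subexponential factor is lost in the next lemma. It is a quantitative form of the recurrence of cocycles of mean zero, see \cite{At}.

\begin{lemma}\label{count}
There is $c>0$ such that, for infinitely many $n$, some atom of $\xi$ contains a set $X\subset G\cap f^{-n}(G)$ of at least $cd^n$ points lying in distinct atoms of $f^{-n}\xi$.
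\end{lemma}
\begin{proof}
Let $\nu_x$ be the conditional measure on $\xi(x)$. The function $I(x):=-\log\nu_x((f^{-1}\xi)(x))-\log d$ is integrable with mean zero. Its Birkhoff sums satisfy $e^{I_n(x)}=d^{-n}/\nu_x((f^{-n}\xi)(x))$. So the number of atoms of $f^{-n}\xi$ meeting $\xi(x)\cap G\cap f^{-n}(G)$ is at least $d^n\int_{G\cap f^{-n}(G)}e^{I_n}\dd\nu_x$. It is therefore enough to show that
$$b_n:=\int_{G\cap f^{-n}(G)}e^{I_n}\dd\nu$$
does not tend to 0.

For $0<s<1$, put $Z_s:=\sum_{n\geq0}s^ne^{I_n}\one_G\circ f^n$. Since $I_n=o(n)$, we have $0<Z_s<\infty$ almost everywhere. The identity $Z_s-\one_G=se^IZ_s\circ f$ gives
$$0\leq\log\frac{Z_s}{Z_s-\one_G}=\log\frac1s-I+\log Z_s-\log Z_s\circ f.$$
Take Birkhoff averages, along times at which $\log Z_s\circ f^n$ stays bounded. We find that the integral of this function is $\log(1/s)$. Hence $\int_GZ_s^{-1}\dd\nu\leq\log(1/s)$. So $Z_s\geq\nu(G)/(2\log(1/s))$ on a subset of $G$ of measure at least $\nu(G)/2$.

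Fix $n_0$. The terms of index $n\leq n_0$ in $Z_s$ are bounded by a finite function independent of $s$. For $s$ close to 1, it follows that
$$\sum_{n>n_0}s^nb_n\geq\frac{\nu(G)^2}{16\log(1/s)}.$$
As $\sum_{n\geq1}s^n\leq1/\log(1/s)$, we get $\sup_{n>n_0}b_n\geq\nu(G)^2/16$.
\end{proof}

Take $n$ large and $X$ as in the lemma. Choose $x^*\in X$ and put $W:=W_{s_0/4}(x^*)$. By (\ref{G}), $W$ contains $W_{s_1}(x)$ for all $x\in X$. Let $\rho:=s_1/(2\ell_0)$, and consider two situations.
\begin{itemize}
\item[(i)] $m_j:=n-j$, $|\zeta|\leq e^{-n}$, and $\eta_j,g$ are as in Proposition \ref{noise}, with $n_*$ fixed and large.
\item[(ii)] $\nu$ is hyperbolic, $m_j:=\min(j,n-j)$, $|\zeta|\leq\rho/(4\ell_0)$, all $\eta_j$ vanish and $g=f^n$.
\end{itemize}
In both cases, put $\rho_j:=\rho e^{-3\epsilon m_j}$ and $\eta_n:=0$.

\begin{lemma}\label{pieces}
The set $W+\zeta$ contains pairwise disjoint open subsets $V_x$, $x\in X$, such that $g(V_x)$ is a disc of radius $\rho$ at $f^n(x)$. For $y_0\in V_x$, the points $y_j:=f(y_{j-1})+\eta_j$ satisfy $|y_j-f^j(x)|<\rho_j$. In particular, $\bigcup_xg(V_x)$ lies in $D_1$ and has $2u$-dimensional volume at least $cd^n$.
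\end{lemma}
\begin{proof}
Write $x_j:=f^j(x)$. Since $x_0,x_n\in G$, we have $\ell(x_j)\leq\ell_0e^{\epsilon m_j}$, so $\rho_j\leq\delta/\ell(x_j)$. As $|\zeta|_x\leq\rho_0/4$, the set $W_{s_1}(x)+\zeta$ contains a disc of radius $\rho_0$ at $x$. In case (i), if $n_*$ is large and $\eta_j\neq0$, then
$$|\eta_j|_{x_j}\leq\ell_0e^{-4\epsilon(n-j)}\leq\epsilon\rho_{j-1}/10.$$
So we can apply (G) $n$ times. Let $V_x$ be the set of points of the initial disc which follow the successive discs.

Suppose that $V_x$ meets $V_{x'}$. Then $|x_j'-x_j|<2\rho_j$, hence
$$|x_j'-x_j|_{x_j}<s_1e^{-2\epsilon m_j}\leq\delta/\ell(x_j).$$
We have $x'\in\xi(x)\subset W_{s_0}(x)$. By induction, $x_j'$ lies in the local unstable manifold of $x_j$ for all $j\leq n$. Finally $x_n'\in W_{s_1}(x_n)\subset\xi(x_n)$, so $x=x'$.

The discs $g(V_x)$ are disjoint because $g$ is injective. Their volumes are bounded below in terms of $\rho$ and $\ell_0$.
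\end{proof}

\noindent{\bf Proof of Theorem \ref{entropy}.} Write $W$ as the graph of $\gamma$, and define $h(x^*+v+v'):=v'-\gamma(v)$ for $v\in E^u_{x^*}$ and $v'\in E^{cs}_{x^*}$. This map is holomorphic on the box of radius $s_0$ at $x^*$, with $|h|\leq1/2$. For $\zeta\in E^{cs}_{x^*}$, we have $W+\zeta\subset\{h=\zeta\}$. All constants below are independent of $n$ and $x^*$.

Assume that $u\leq p-1$. Let $\chi$ be a cut-off function in this box, equal to 1 on the box of radius $s_0/2$. Define
$$\phi:=\frac1n\log(|h|^2+e^{-2n}),\qquad\psi:=\chi^2e^\phi+A|x|^2.$$
We have $e^{-2}\leq e^\phi\leq1$. By the Cauchy-Schwarz inequality,
$$\ddc(\chi^2e^\phi)\geq e^\phi\big(\chi^2\ddc\phi+\ddc\chi^2-4\,\dd\chi\wedge{\rm d^c}\chi\big).$$
So, for a fixed large $A$, the function $\psi$ is p.s.h., uniformly bounded on $D$, and $\ddc\psi\geq e^{-2}\chi^2\ddc\phi$. For a fixed large $A'$, the closed form
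$$S:=(\ddc\psi)^{k-p+1}-(A\omega)^{k-p+1}+A'S_*$$
is positive, is supported in $M\times\overline N_4$, and dominates $(\ddc\psi)^{k-p+1}$ on $D_1$. By Stokes' theorem, $\|S\|=A'\|S_*\|$.

The measure $(\ddc\log(|\zeta|^2+e^{-2n}))^{k-u}$ on $E^{cs}_{x^*}$ gives the ball $\{|\zeta|\leq e^{-n}\}$ a mass independent of $n$. Hence there is a probability measure $\sigma$ on this ball such that
$$S\wedge(\ddc\psi)^{p-1-u}\geq cn^{-(k-u)}\int[W+\zeta]\,\dd\sigma(\zeta).$$
Let $g$ be given by Proposition \ref{noise} for $S$. Push this inequality forward by $g$ and take masses on $M_2\times N$. The function $\psi\circ g^{-1}$ is smooth, p.s.h. and uniformly bounded near the support of $g_*S$. Lemma \ref{pieces}(i) and the Chern-Levine-Nirenberg inequality, with cut-off functions depending only on $z$, give
$$cn^{-k}d^n\leq\int_{M_2\times N}g_*S\wedge\big(\ddc(\psi\circ g^{-1})\big)^{p-1-u}\wedge\omega^u\leq C\|g_*S\|\leq Cn^{-k-1}d^n.$$
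This is impossible for $n$ large. So $u\geq p$. The same argument for $f^{-1}$ gives at least $k-p$ negative exponents. Thus $\nu$ is hyperbolic and $u=p$.

We now use situation (ii). The average of $[W+\zeta]$ over $\zeta\in E^{cs}_{x^*}$, $|\zeta|\leq\rho/(4\ell_0)$, is a bounded form on $D_1$. It is therefore at most $CT_*$. Also $R_*\geq c\omega^p$ on $D_1$. Let $E_n$ be the set of points $y$ such that, for some $x\in X$, $|f^j(y)-f^j(x)|<\rho_j$ for $0\leq j\leq n$. By Lemma \ref{pieces}, the probability measure $\sigma_n:=T_*\wedge\Lc_v^nR_*$ satisfies $\sigma_n(E_n)\geq c$.

Let $\varphi\geq0$ be continuous on $\overline D$. Its Birkhoff averages of length $n$ on $E_n$ converge uniformly to $\langle\nu,\varphi\rangle$. Since $(f^j)_*\sigma_n=\Lc_h^jT_*\wedge\Lc_v^{n-j}R_*$, (B) gives, along our sequence of $n$,
$$\langle\mu,\varphi\rangle=\lim\int\frac1n\sum_{j<n}\varphi\circ f^j\,\dd\sigma_n\geq c\langle\nu,\varphi\rangle.$$
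So $\nu\leq c^{-1}\mu$, and $\nu=\mu$ by ergodicity. \hfill$\square$

\section{Periodic points}

Let $\lambda_1\geq\cdots\geq\lambda_k$ be the exponents of $\mu$, and $L_q:=\lambda_1+\cdots+\lambda_q$. Let $P_n$ be the set of fixed points of $f^n$. Let $P_{n,\epsilon}$ be the set of $x\in P_n$ such that the eigenvalues $t_i$ of $Df^n(x)$, ordered by decreasing modulus, satisfy $|\frac1n\log|t_i|-\lambda_i|<\epsilon$. For $\epsilon$ small, these are saddle points.

\begin{theorem}\label{periodic}
The map $f^n$ has $d^n$ fixed points counted with multiplicity. If $\epsilon>0$ and $P_{n,\epsilon}\subset Q_n\subset P_n$, then $d^{-n}\sum_{x\in Q_n}\delta_x\to\mu$.
\end{theorem}

The map $F(x,y):=(f(x),f^{-1}(y))$ is horizontal-like of degree $d^2$ on $D^2$, after a permutation of the coordinates \cite[Section 7]{DS}. By (B), its equilibrium measure is $\mu\otimes\mu$. We denote its operators and its set $\Vc$ by $\Lc_v^F$, $\Lc_h^F$ and $\Vc^F$. Let $\Delta_r$ be the pull-back of $\Omega_r$ by $(x,y)\mapsto x-y$. For $r\leq1/2$, this is a normalized positive closed form, horizontal on the region where $F_*$ uses it and vertical on the region where $F^*$ uses it.

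Let $\psi(x_1,\ldots,x_n)$ and $L$ be one of the following:
\begin{itemize}
\item $\psi=\sum\varphi(x_i)$ with $\varphi$ smooth and p.s.h. on $\C^k$, and $L=\langle\mu,\varphi\rangle$;
\item $\psi=\log\|\ext^q(Df(x_n)\cdots Df(x_1))\|$ for the Hilbert-Schmidt norm, and $L=L_q$.
\end{itemize}
These functions are smooth, p.s.h. and subadditive. On the compact sets that we consider, adding a point at either end changes $\psi$ by $O(1)$, and the gradient of $\psi$ is at most $e^{Cn}$. Define on $F^{-n}(D^2)$
\begin{align*}
\alpha_n(x)&:=\tfrac1n\psi(x,\ldots,f^{n-1}(x))-L,\qquad\beta_n(y):=\tfrac1n\psi(f^{-n}(y),\ldots,f^{-1}(y))-L,\\
v_n(x,y)&:=\tfrac1{2n}\psi(f^{-n}(y),\ldots,f^{-1}(y),x,\ldots,f^{n-1}(x))-L.
\end{align*}
Then $2v_n\leq\alpha_n+\beta_n$. By Kingman's theorem, $\alpha_n,\beta_n\to0$ in $L^1(\mu)$ and $\int v_n(x,x)\dd\mu(x)\geq0$. We write $t^+:=\max(t,0)$.

\begin{proposition}\label{LLN}
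Let $K>0$, let $e^{-Kn}\leq r_n\leq1/2$, and let $\Rc_n\in\Vc^F$ be arbitrary. Then the probability measures $\sigma_n:=\Delta_{r_n}\wedge(\Lc_v^F)^n\Rc_n$ satisfy
$$\int(\alpha_n^++\beta_n^++|v_n|)\,\dd\sigma_n\to0.$$
\end{proposition}
\begin{proof}
The function $\varphi_i:=\alpha_i^++\beta_i^+$ is continuous and p.s.h. near $\Kc\times\Kc$. By subadditivity,
$$\alpha_n^++\beta_n^+\leq\frac1n\sum_{j=0}^{n-i}\varphi_i\circ F^j+\frac{Ci}n.$$
We have $(F^j)_*\sigma_n=(\Lc_h^F)^j\Delta_{r_n}\wedge(\Lc_v^F)^{n-j}\Rc_n$. When $j$ and $n-j$ tend to infinity, the two factors converge to the Green currents of $F$ by Corollary \ref{rigid}. The intersections of their supports shrink to $\Kc\times\Kc$. So (C) gives
$$\limsup_{n\to\infty}\int(\alpha_n^++\beta_n^+)\dd\sigma_n\leq\langle\mu\otimes\mu,\varphi_i\rangle,$$
and the right hand side tends to 0 as $i\to\infty$. In particular, $\int v_n^+\dd\sigma_n\to0$. It remains to show that $\liminf\int v_n\dd\sigma_n\geq0$.

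Fix a small $\theta>0$ and put $l:=n-\lfloor\theta n\rfloor$. For $l\leq j\leq n$, the forms $\Phi_j:=(\Lc_h^F)^j(v_l\Delta_{r_n})$ are test forms for $F$, with $\Cc^1$ norm at most $e^{Cn}$. The first part holds for arbitrary $\Rc_n$, so $m(\Phi_l)\leq o(1)$.

We claim that $m(\Phi_n)\geq0$. For $i>n$, the pairing of $v_l(\Lc_v^F)^i(R_*\otimes T_*)$ with $[x-y=\eta]$ is p.s.h. in $\eta$. The submean inequality gives
$$m(\Phi_n)\geq\langle(\Lc_v^F)^i(R_*\otimes T_*),v_l\Delta_{r_n}\rangle\geq\int v_l(x,x)\,\Lc_v^iR_*\wedge\Lc_h^iT_*.$$
By (B), the last integral tends to $\int v_l(x,x)\dd\mu\geq0$ as $i\to\infty$. This proves the claim.

By (\ref{tele}), there is $j$ with $l\leq j<n$ and $\gap(\Phi_j)=o(1/n)$. Lemma \ref{basic}(c), with $r=e^{-(C+1)n}$, yields $\osc(\Phi_n)\leq\osc'(\Phi_j)=o(1)$. Hence
$$\int v_l\,\dd\sigma_n=\langle\Rc_n,\Phi_n\rangle\geq-o(1).$$
Since $|v_n-v_l|\leq C\theta$ on the support of $\sigma_n$, we conclude by letting $\theta\to0$.
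\end{proof}

\noindent{\bf Proof of Theorem \ref{periodic}.} For $n=1$, a fixed point is a solution of $x-f(x)=0$, and the count follows from (A) applied to the graph of $f$ and the diagonal. For $n\geq2$, write $n=n_1+n_2$ with $n_1=\lfloor n/2\rfloor$, and define on $f^{-n_1}(D)\times f^{-n_2}(D)$
$$\Pi(x_1,x_2):=\big(x_1-f^{n_2}(x_2),\ x_2-f^{n_1}(x_1)\big).$$
Over $\B_1\times\B_1$, the points $x_i$ and $f^{n_i}(x_i)$ lie in $\overline D_1$. So $\Pi$ is proper there, and is a ramified covering. Its zeros correspond to the fixed points of $f^n$, with the same multiplicities.

Let $r:=e^{-Kn}$, with $K$ large, and $\sigma:=d^{-n}\Pi^*(\Omega_r\otimes\Omega_r)$. In the coordinates $(x,y)=(x_1,f^{n_2}(x_2))$, we have
$$\sigma=\Delta_r\wedge d^{-n}(f^{n_1}\times f^{-n_2})^*\Delta_r.$$
By (A), its mass is 1. So $\Pi$ has degree $d^n$, which is the first assertion. Moreover, $\sigma=\Delta_r\wedge(\Lc_v^F)^{n_1-1}\Rc$ with $\Rc\in\Vc^F$. The same holds in the coordinates $(x_2,f^{n_1}(x_1))$.

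Put $A:=Df^{n_1}(x_1)$ and $B:=Df^{n_2}(x_2)$. Apply Proposition \ref{LLN} in both systems of coordinates. We obtain a set $E$, with $\sigma(E)\to1$, on which the following holds uniformly. The empirical measures of the two orbit segments, taken together, tend to $\mu$, and for every $q$
\begin{gather*}
\|\ext^qA\|\leq e^{n_1L_q+o(n)},\qquad\|\ext^qB\|\leq e^{n_2L_q+o(n)},\\
\|\ext^q(AB)\|=e^{nL_q+o(n)},\qquad\|\ext^q(BA)\|=e^{nL_q+o(n)}.
\end{gather*}
The second line forces equality in the first.

We now estimate the eigenvalues $t_i$ of $BA$, in the spirit of the avalanche principle \cite{GS}. Let $q$ be such that $\lambda_q>\lambda_{q+1}$. The ratio of the second singular value of $\ext^qA$ to the first is comparable to
$$\|\ext^{q+1}A\|\,\|\ext^{q-1}A\|\,\|\ext^qA\|^{-2}\leq e^{-cn},$$
and similarly for $B$. After division by their operator norms, $\ext^qA$ and $\ext^qB$ are thus within $e^{-cn}$ of rank one operators $A',B'$ of norm 1. For such operators, $|{\rm tr}(B'A')|=\|A'B'\|\,\|B'A'\|$. Therefore $|{\rm tr}\,\ext^q(BA)|=e^{nL_q+o(n)}$.

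It follows that $\frac1n\log|t_1\cdots t_q|\leq L_q+o(1)$ for all $q$, with equality when $\lambda_q>\lambda_{q+1}$ and when $q=0$ or $k$. The left hand side is concave in $q$, and $L_q$ is affine between these values. So equality holds for all $q$, that is, $\frac1n\log|t_i|=\lambda_i+o(1)$. By Theorem \ref{entropy},
$$|\det D\Pi|=|\det({\rm id}-BA)|\geq1\quad\mbox{on }E.$$

There is $C$, independent of $K$ and $n$, such that $\Pi$ is defined on the ball of radius $e^{-Cn}$ around each point of $E$, with first and second derivatives bounded by $e^{Cn}$. We apply the inverse function theorem. After increasing $C$, the map $\Pi$ multiplies distances in this ball by at least $e^{-Cn}$, and its image contains a ball of radius $e^{-2Cn}$ around the image of the center. For $K$ large, each point of $E$ is thus within $2e^{(C-K)n}$ of a zero of $\Pi$. Distinct points of $E$ in the same fiber of $\Pi$ give distinct zeros. For $K$ large, these zeros satisfy the same estimates as the points of $E$.

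Some fiber contains $(1-o(1))d^n$ points of $E$. So $(1-o(1))d^n$ points belong to $P_{n,\epsilon}$ and have orbits whose empirical measures tend uniformly to $\mu$. The measure $d^{-n}\sum_{x\in P_n}\delta_x$, counted with multiplicities, is an invariant probability measure. Hence it converges to $\mu$. It differs from $d^{-n}\sum_{x\in Q_n}\delta_x$ by a mass $o(1)$. \hfill$\square$

\section{Speed of convergence}

Hyperbolicity allows us to improve the speed in Theorem \ref{random} for a single map.

\begin{theorem}\label{speed}
For every smooth horizontal $(k-p,k-p)$-form $\Phi$ and every $s>0$,
$$\sup_{R\in\Cc_v^1(D)}|\langle d^{-n}(f^n)^*R-T_+,\Phi\rangle|=O(n^{-s}).$$
\end{theorem}

We need the following refinement of Lemma \ref{potential}.

\begin{lemma}\label{refined}
For every $A>0$, there is an integer $B$ such that, with $r=e^{-An}$,
$$\min_{Bn\leq j\leq2Bn}\|\Lc_h^j(S*\Omega_r)\|=o(1)\,\|S\|\qquad\mbox{as }n\to\infty,$$
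uniformly over the forms $S$ in Lemma \ref{potential}.
\end{lemma}
\begin{proof}
Assume $\|S\|=1$. Put $S_r:=S*\Omega_r$, and let $T$ be as in (\ref{T}). The $\Cc^1$ norms of $S_r$ and $T$ are at most $e^{A'n}$, where $A'$ depends only on $A$. Put $\kappa:=\lambda_p/10$, choose an even $B\geq A'/\kappa$, and let $l:=Bn$. For $q=p-1$ or $p$, consider the p.s.h. function $v:=\frac1l\log\|\ext^qDf^l\|-L_q$ on $f^{-l}(D)$. We have
\begin{equation}\label{product}
\sup_{R\in\Vc}\int|v|\,T\wedge\Lc_v^lR=o(1).
\end{equation}
To see this, apply Proposition \ref{LLN} with $l/2-1$ iterates to the normalization of $\Lc_vR\otimes\Lc_hT$. The form $|v_{l/2-1}(x,y)|\Lc_h^{l/2}T(y)$ is $e^{Cl}$-Lipschitz in $y$. So, for $K$ large, replacing $\Delta_{e^{-Kl}}$ by the diagonal changes the integral by $o(1)$. On the diagonal, $v_{l/2-1}=v\circ f^{-l/2}+O(1/l)$, and (\ref{product}) follows.

Let $Q(s,t)$ be a convolution of $\max(s,t-\kappa)+\max(s+t,\kappa)-\kappa$ with a radial kernel of small support. This function is convex and non-decreasing in each variable, with $\partial_tQ\leq2$. For $-\kappa\leq t\leq0$, it equals $s$ if $|s|\leq\kappa/2$, and $\partial_tQ=1$ if $|s|\geq3\kappa$. Define
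$$Q_0(x):=Q(v(x),0),\qquad Q_1(x,\eta):=Q\Big(v(x),\frac\kappa{An}(U_r-U_1)(\eta)\Big).$$
Then $Q_0$ is p.s.h., $Q_1=Q_0$ for $|\eta|\geq1$, and $|Q_0|+|Q_1-Q_0|\leq C|v|$. Moreover,
$$\ddc Q_1\geq\frac\kappa{An}\big(\one_{\{|v|\geq3\kappa\}}\ddc U_r-2\,\ddc U_1\big).$$
With the notation of Section \ref{translations}, put
$$\Psi:=\pi_*\big((Q_1-Q_0)H^*S\wedge\Theta_r\big)+Q_0T+\frac Cn\Phi_*.$$
By (\ref{T}), $\ddc Q_0\wedge T$ compensates the term in $-\ddc Q_0$. For $C$ large, $\frac CnS_*$ compensates the term in $-\ddc U_1$. So
$$\ddc\Psi\geq\frac\kappa{An}\one_{\{|v|\geq3\kappa\}}S_r.$$
By (\ref{T}) and (\ref{product}), the test form $\Lc_h^l\Psi$ has oscillation $o(1)$. Hence (\ref{summable}) gives
\begin{equation}\label{bad}
\sum_{j\geq l}\|\Lc_h^j(\one_{\{|v|\geq3\kappa\}}S_r)\|=o(n).
\end{equation}

Let $Y$ be the set where $|v|<3\kappa$ for both values of $q$. On $Y$, we have $\|\ext^{p-1}Df^l\|\leq e^{-4\kappa l}\|\ext^pDf^l\|$. Since $T_*$ and $R_*$ are strictly positive on the relevant sets,
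$$\|\Lc_h^l(\one_YS_r)\|\leq Ce^{A'n-8\kappa l}\int T_*\wedge\Lc_v^lR_*\leq Ce^{-7\kappa l}.$$
Each further iteration multiplies the mass by at most $C_f$. So, for a fixed small $\theta>0$, we have $\|\Lc_h^j(\one_YS_r)\|=o(1)$ whenever $l\leq j\leq(1+\theta)l$. By (\ref{bad}), the contribution of the complement of $Y$ is $o(1)$ for one of these $j$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{speed}.} As in Theorem \ref{random}, we can assume that $\Phi$ is a test form, and we have to bound $o_n:=\osc(\Phi_n)$. Put $S_n:=\ddc\Phi_n$, $\delta_n:=\|S_n\|$ and $\Sigma_n:=\sum_{j\geq n}\delta_j$, which is finite by (\ref{summable}). The $\Cc^1$ norm of $S_n$ grows at most exponentially. So there is $A$ such that
\begin{equation}\label{regular}
S_n\leq S_n*\Omega_{e^{-An}}+e^{-n}S_*\quad\mbox{on }M_1\times N.
\end{equation}
By Lemma \ref{potential}, there is a test form $\Psi_n$ on $M_1\times N$ with $\ddc\Psi_n\geq S_n$ and $|\langle\cdot,\Psi_n\rangle|\leq\epsilon_n:=C(n\delta_n+e^{-n})$ on $\Vc'$. In particular, $\Sigma_{n+1}\leq C\epsilon_n$.

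Choose $i\in[n,2n]$ with $\delta_i\leq\Sigma_n/n$. By (\ref{regular}) and Lemma \ref{refined}, there is $j\leq2Bi$ such that $\delta_{i+j}\leq o(1)\delta_i+Ce^{-i}$. With $B':=4B+3$, we get
$$\Sigma_{B'n}\leq C\epsilon_{i+j}\leq o(1)\Sigma_n+Cne^{-n}.$$
It follows that $\Sigma_n$, and hence $\epsilon_n$, is $O(n^{-s})$ for every $s$.

Both $\Phi_{n+1}$ and $\Lc_h\Psi_n-\Phi_{n+1}$ are test forms. Apply Lemma \ref{basic}(a) to each of them, with the same smooth $R$, and add the two inequalities. We obtain
$$o_{n+1}\leq C\big(\osc(\Phi_{n+1})-\osc'(\Phi_{n+1})\big)+C\epsilon_n\leq C(o_{n+1}-o_{n+2})+C\epsilon_n.$$
Thus $o_{n+2}\leq(1-1/C)o_{n+1}+\epsilon_n$, and $o_n=O(n^{-s})$ for every $s$. \hfill$\square$

\begin{remark}\rm
We leave open whether the speed in Theorem \ref{speed} is always exponential, and whether $\mu$ is always exponentially mixing. The proof above uses the exponential bound on the derivatives of $\ddc\Phi_n$. It does not apply to the singular currents $\varphi T_-$ which govern the correlations of $\mu$.
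\end{remark}

\begin{thebibliography}{99}
\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, {\it J. London Math. Soc.} {\bf 13} (1976).
\bibitem{BLS1} E. Bedford, M. Lyubich, J. Smillie, Polynomial diffeomorphisms of $\C^2$, IV, {\it Invent. Math.} {\bf 112} (1993).
\bibitem{BLS2} E. Bedford, M. Lyubich, J. Smillie, Distribution of periodic points of polynomial diffeomorphisms of $\C^2$, {\it Invent. Math.} {\bf 114} (1993).
\bibitem{BDR1} F. Bianchi, T.-C. Dinh, K. Rakhimov, Monotonicity of dynamical degrees for H\'enon-like and polynomial-like maps, arXiv:2307.10665.
\bibitem{BDR2} F. Bianchi, T.-C. Dinh, K. Rakhimov, H\"older continuity and laminarity of the Green currents for H\'enon-like maps, arXiv:2407.01984.
\bibitem{dT1} H. De Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, {\it Invent. Math.} {\bf 172} (2008).
\bibitem{dT2} H. De Th\'elin, Sur les automorphismes r\'eguliers de $\C^k$, {\it Publ. Mat.} {\bf 54} (2010).
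\bibitem{DNS} T.-C. Dinh, V.-A. Nguy\^en, N. Sibony, Dynamics of horizontal-like maps in higher dimension, {\it Adv. Math.} {\bf 219} (2008).
\bibitem{DS} T.-C. Dinh, N. Sibony, Geometry of currents, intersection theory and dynamics of horizontal-like maps, {\it Ann. Inst. Fourier} {\bf 56} (2006); arXiv:math/0409272.
\bibitem{DS2} T.-C. Dinh, N. Sibony, Super-potentials of positive closed currents, intersection theory and dynamics, {\it Acta Math.} {\bf 203} (2009).
\bibitem{Du} R. Dujardin, H\'enon-like mappings in $\C^2$, {\it Amer. J. Math.} {\bf 126} (2004).
\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, {\it Ann. of Math.} {\bf 154} (2001).
\bibitem{LY} F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms, I, {\it Ann. of Math.} {\bf 122} (1985).
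\bibitem{LZ1} M. Luo, Q. Zhou, Equidistribution of saddle periodic points for H\'enon-like maps, arXiv:2502.20103.
\bibitem{LZ2} M. Luo, Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds, arXiv:2610.28617.
\end{thebibliography}

\end{document}
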